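\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\T}{\mathbb T^3}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\dd}{\mathbf d}
\newcommand{\ff}{\mathbf f}
\newcommand{\YY}{\mathbf Y}
\newcommand{\se}{\mathsf e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\im}{Im}

\title[Anomalous dissipation after blowup]{Anomalous dissipation after finite time blowup of the 3D Euler equations with smooth initial data}
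\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Motivated by the recent constructions of singularities for the 3D incompressible Euler equations, we study the flow after the blowup time. We prove that the unforced equations on the torus can dissipate kinetic energy starting from smooth initial data. For a set of $C^\infty$ data that is dense in the $C^\theta$ norm for every $\theta<1$, the classical solution blows up at a finite time $T$. For every $\beta<1/3$ it has infinitely many $C^\beta$ continuations whose energy is strictly decreasing after $T$. This proves the dissipative part of Onsager's conjecture for the Cauchy problem with smooth data. The same data admit infinitely many global weak solutions that satisfy the local energy inequality and come to rest in finite time. The singularity is produced by the wave cascade of OpenAI and of Alp\"oge, Buckmaster and Coiculescu. The main new step is a second cascade, which starts at the blowup time and carries an energy deficit from infinitely small scales to large scales.
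\end{abstract}

\maketitle

\section{Introduction}

We consider the three-dimensional (3D) incompressible Euler equations
\begin{equation}\label{euler}
\pa_t u+\dv(u\otimes u)+\na p=0,\qquad \dv u=0,\qquad u(0)=u_0,
\end{equation}
on $\T=(\R/2\pi\Z)^3$. Smooth solutions conserve the kinetic energy $E(u)=\frac12\int|u|^2$. Two questions have guided much of the work on \eqref{euler}. The first is whether smooth data can produce a singularity in finite time. The second, raised by Onsager \cite{Ons}, is whether an ideal fluid can lose kinetic energy without the help of viscosity. They are linked by weak-strong uniqueness \cite{BDS}. Call a weak solution \emph{admissible} if its energy never exceeds $E(u_0)$. Such a solution agrees with the classical solution as long as the latter exists. Hence a smooth flow can begin to dissipate only after it has become singular. This is a principal physical reason to look for singularities; see \cite{BT}.

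The first question has now been answered. Following the computations of Luo and Hou \cite{LH} and Elgindi's construction with $C^{1,\alpha}$ velocity \cite{Elg}, Chen and Hou proved blowup in a cylinder, first for $C^{1,\alpha}$ data \cite{CH1} and then, with computer assistance, for smooth data \cite{CH2}. Blowup from smooth data without boundary or force was obtained in 2026 by OpenAI \cite{OAI} on $\R^3$ (see the exposition \cite{Zh}) and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC} on $\T$. These theorems describe the solution up to the blowup time.

Concerning the second question, $C^\beta$ solutions conserve energy if $\beta>1/3$ \cite{CET}. For $\beta<1/3$, Isett \cite{Is1} constructed solutions that do not, and Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV} made the energy strictly decreasing. Those dissipative solutions are rough from the start, and their initial data come out of the construction. To our knowledge, it has remained open whether an admissible solution of \eqref{euler} with \emph{smooth} initial data can lose energy, or can fail to be unique.

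\subsection{Main results}

Our first result shows that both happen, at every H\"older exponent below Onsager's threshold and for a dense set of smooth data.

\begin{thm}\label{thm1}
Let $\bar u\in C^\infty(\T)$ be divergence-free with zero mean, and let $0<\theta<1$, $\varepsilon>0$. There exist a divergence-free $u_0\in C^\infty(\T)$ with $\|u_0-\bar u\|_{C^\theta}<\varepsilon$, times $0<T<\varepsilon$ and $T_1>T$, and a continuous function $\se_*\ge0$ with
\begin{equation}\label{estar}
\se_*=E_0:=E(u_0)\ \text{ on }[0,T],\qquad \se_*<E_0\ \text{ on }(T,\infty),\qquad \se_*=0\ \text{ on }[T_1,\infty),
\end{equation}
such that the following holds.
\begin{enumerate}
\item[(i)] The classical solution of \eqref{euler} exists on $[0,T)$, and $\int_0^T\|\curl u(t)\|_{L^\infty}dt=\infty$.
\item[(ii)] Let $0<\beta<1/3$ and $T'>T$, and let $\se\in C^\infty([0,T'])$ be positive with $\se_*\le\se\le E_0$. Then \eqref{euler} has infinitely many weak solutions $u\in C([0,T'];C^\beta(\T))$ that agree with the classical solution on $[0,T)$ and satisfy $E(u(t))=\se(t)$ for all $t\in[0,T']$.
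\end{enumerate}
\end{thm}

By \eqref{estar}, $\sup_{s\ge t}\se_*(s)<E_0$ for every $t>T$. So $\se$ can be chosen strictly decreasing on $[T,T']$, and if $T'>T_1$ the final energy $\se(T')$ can be as small as we like. The range of exponents is sharp up to the endpoint, by \cite{CET}.

One may hope to restore uniqueness by imposing the local energy inequality of Duchon and Robert \cite{DR}. Our second result shows that this fails as well. We normalize the measure on $\T$ to have total mass one.

\begin{thm}\label{thm2}
Let $u_0,T,\se_*$ be as in Theorem \ref{thm1}, and let $\se\in C^\infty([0,\infty))$ be non-increasing with $\se_*\le\se\le E_0$. Then \eqref{euler} has infinitely many global weak solutions $u\in L^\infty(0,\infty;L^3(\T))$ with bounded pressure that agree with the classical solution on $[0,T)$, satisfy $E(u(t))=\se(t)$ for a.e.\ $t$, and obey
\begin{equation}\label{lei}
\pa_t\frac{|u|^2}2+\dv\Big(\Big(\frac{|u|^2}2+p\Big)u\Big)=\dot\se(t)\le0\qquad\text{in }\mathcal D'((0,\infty)\times\T).
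\end{equation}
In particular, there are such solutions that vanish identically after a finite time.
\end{thm}

\subsection{Main ingredients in the analysis}

A \emph{subsolution} is a triple $(v,p,R)$, with $R$ a nonnegative symmetric matrix field, such that
\begin{equation}\label{ER}
\pa_tv+\dv(v\otimes v+R)+\na p=0,\qquad\dv v=0.
\end{equation}
Its \emph{total energy} is $E(v)+\frac12\int\tr R$. Convex integration turns suitable subsolutions into weak solutions with that energy. The main task is to find a subsolution that starts from $u(T)$ and has total energy below $E_0$ for all $t>T$.

A stress $R$ placed in a shear of strength $h$, along the compressed direction, drains $E(v)$ at the rate $\frac h2\int\tr R$. It adds only $\frac12\int\tr R$ to the total energy. Thus an existing deficit $E_0-E(v)$ can pay for a stress that makes the deficit grow exponentially, at a rate comparable to $h$. In a Lipschitz flow, a deficit that starts at zero stays at zero. Our flow, however, contains at time $T$ infinitely many nested shear layers, with strengths $h_j$ and frequencies $k_j$ such that
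\[
\sum_j\frac{\log k_{j+1}}{h_j}<\infty .
\]
The $j$-th layer raises the deficit from a negative power of $k_{j+1}$ to the same power of $k_j$, in a time slightly longer than $h_j^{-1}\log k_{j+1}$. We use the layers in the reverse order of their creation. The deficit then becomes positive immediately after $T$.

There are three difficulties. Firstly, the layers are very unstable, and a stress imposed on a given blowup solution could destroy them. We therefore build the stresses into the construction of the initial data. Each layer comes with a force that acts only after $T$, and the response to this force is controlled by a boundary value problem in time. Secondly, each layer is under control only for a short time after $T$. We remove layer $j+1$ while layer $j$ is being used, as soon as the deficit can pay for the removal. Thirdly, the stresses are localized and have rank one, whereas convex integration up to the exponent $1/3$ needs an almost isotropic stress. We convert them by one family of shear waves whose frequency diverges as $t\downarrow T$.

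The blowup mechanism is not ours. Amplification of each layer by the previous one goes back to C\'ordoba and Mart\'inez-Zoroa \cite{CM}; see also \cite{CMZ,AB}. From \cite{OAI,Zh,ABC} we take the reduced equations for a turning Craik--Criminale wave, the profile with one-sided slope, and the use of an upper bound on the pressure Hessian to solve boundary value problems in time. We need a version of this construction that carries forces and continues each layer past $T$. We prove it in full, in an analytic Lagrangian setting. The only substantial result that we quote is a proposition of Daneri, Runa and Sz\'ekelyhidi \cite{DRS}, stated below as Proposition \ref{drs}.

\subsection{Review of other related works}

Data with infinitely many admissible solutions were first constructed in \cite{DLS10}. They are dense in $L^2$ \cite{SW}, also within H\"older classes \cite{DS,DRS}. Further examples include vortex sheets \cite{Sz}, power-law vortices \cite{Men} and the classes in \cite{CZZ}. For solutions with the local energy inequality, see \cite{DLS10,Is2,DLK,GK}. Demmel and Wiedemann \cite{DW} recently showed that every divergence-free $L^2$ datum has an admissible solution. That statement covers data with global smooth solutions, so it cannot give a loss of energy or of uniqueness.

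Non-uniqueness from smooth data is known for the compressible Euler equations \cite{CKMS}. It is also known for the incompressible equations in an annulus \cite{BSW}, where it is generated by the wall and weak-strong uniqueness fails. On the torus there is no such effect, which is why we work there rather than in the cylinder of \cite{CH1,CH2}. An instability that travels from small to large scales also appears in Coiculescu's work on planar non-uniqueness, described in \cite[Section 1]{ABC}.

\medskip
\noindent\textbf{Organization of the paper.}
In Section \ref{sec2} we derive the leading order system for an oscillatory layer. In Section \ref{sec3} we turn a solution of this system into an exact flow. Section \ref{sec4} constructs the layers and the initial data, and Section \ref{sec5} constructs the subsolution. The theorems are proved in Section \ref{sec6}. Section \ref{sec7} contains concluding remarks. Two convex integration lemmas are proved in the Appendix.

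\medskip
\noindent\textbf{Notations.}
We write $(\na u)_{ij}=\pa_ju_i$, $a\otimes b=ab^T$ and $(\dv A)_i=\sum_j\pa_jA_{ij}$. A dot denotes $\pa_t$. The positive constants $C,c$ may change from line to line. They are absolute in Sections \ref{sec2} and \ref{sec3}, and may depend on $\bar u$ and $T$ afterwards. Pressures have zero mean, and $\Delta^{-1}$ acts on the mean-zero part of a function. The projection onto divergence-free fields, constants included, is $\mathbb P$. We use the operator $\cR$ of order $-1$ from \cite{DLS13}: $\cR w$ is symmetric and trace-free, and $\dv\cR w=w-\int w$. For $0<\alpha<1$, $\cR$ maps $L^\infty$ to $C^\alpha$, and $\cR\dv$ is bounded on $C^\alpha$.

\section{Derivation of the leading order system}\label{sec2}

\subsection{The setup}
We describe a flow by its particle map $X(t,a)$, and we prescribe the force as a function of the label $a$.

\begin{definition}
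Let $K\ge2$ and $0<S\le1$. A \emph{$K$-flow} on $[0,S]$ is a pair $(X,G)$ of real vector functions with the following properties. The functions $X-a$ and $G$ are periodic in $a$. They extend to $|\im a|<1/K$, smoothly in $t$ and holomorphically in $a$, with $|X-a|,|\dot X|,|\ddot X|,|G|\le K$. Moreover $X(0,a)=a$, $\int\dot X=\int G=0$, and $F=\na X$ satisfies
\begin{equation}\label{lag}
\det F=1,\qquad F^T(\ddot X-G)\ \text{ is the gradient of a periodic function.}
\end{equation}
\end{definition}

The map $X(t)$ is a covering of $\T$ of degree one, hence a volume-preserving diffeomorphism. The velocity $U=\dot X\circ X^{-1}$ solves the Euler equations with force $G\circ X^{-1}$. Its gradient and its pressure Hessian along trajectories are
\[
M=\dot FF^{-1},\qquad H=(\na G-\ddot F)F^{-1}=H^T .
\]
By Cauchy's estimate, on $|\im a|\le1/(2K)$ the matrices $F^{\pm1}$, their first two time derivatives, $H$, and the gradients of all of these are bounded by $K^C$. We will assume the one-sided bound $S^2H\le I$ for real $a$. It implies
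\begin{equation}\label{coer}
\int_0^t\big(|\dot y|^2-y\cdot Hy\big)\ge\frac12\int_0^t|\dot y|^2\qquad\text{if }y(0)=0,\ t\le S,
\end{equation}
because $\int_0^t|y|^2\le\frac{t^2}2\int_0^t|\dot y|^2$.

\subsection{Reformulation using a fast variable}
Fix $k\gg1$ and $0\ne n_0\in k^{-1}\Z^3$. We perturb $(X,G)$ to $(X+Z,G+G')$, where $Z$ and $G'$ depend on $(t,a,\phi)$, are periodic in $(a,\phi)$, and are evaluated at $\phi=kn_0\cdot a$. On such functions the gradient acts as $\na_k=\na+kn_0\pa_\phi$. Put
\[
n=F^{-T}n_0,\qquad\na_x=F^{-T}\na,\qquad B=(\na Z)F^{-1},\qquad\dv_xZ=\tr B=\dv(F^{-1}Z).
\]
Then $F+\na_kZ=(I+B+kZ_\phi\otimes n)F$ and
\[
(\na_kZ)^T(\ddot X-G)=\na_k\big(Z\cdot(\ddot X-G)\big)+F^THZ.
\]
Hence the perturbed pair satisfies \eqref{lag} if, for some scalar $Q(t,a,\phi)$,
\begin{equation}\label{two}
\ddot Z+HZ+\na_xQ+kQ_\phi\,n=\mathsf f-\mathsf s\,n,\qquad\dv_xZ+kn\cdot Z_\phi=\mathsf c,
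\end{equation}
where
\begin{equation}\label{nonl}
\begin{gathered}
\mathsf f=G'-B^T(\ddot Z-G'),\qquad\mathsf s=kZ_\phi\cdot(\ddot Z-G'),\\
\mathsf c=1+\tr B-\det(I+B)-kn\cdot\big(\adj(I+B)-I\big)Z_\phi .
\end{gathered}
\end{equation}
The components of $\na_k$ commute and have constant coefficients, so $\det(F+\na_kZ)$ has mean one in $(a,\phi)$. Consequently $\mathsf c$ has mean zero in $(a,\phi)$ for \emph{every} $Z$.

\subsection{The leading order system}
Take $Z=k^{-1}hf(\phi)b(t,a)$ with $1\ll h\ll k$ and $f$ of zero mean. Keeping the largest oscillatory terms in \eqref{two} gives, for each label,
\begin{equation}\label{jac}
\ddot b+Hb+\varpi n=0,\qquad n\cdot b=0,
\end{equation}
with a scalar multiplier $\varpi$. The velocity amplitude is $q=\dot b-Mb$. At times when $G=0$ we have $\dot M+M^2+H=0$, and \eqref{jac} yields the equations of Craik and Criminale \cite{CC},
\begin{equation}\label{cc}
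\dot n=-M^Tn,\qquad\dot q=-Mq-\varpi n,\qquad n\cdot q=0,\qquad\varpi=-\frac{2\,n\cdot Mq}{|n|^2}.
\end{equation}
The first and third of these hold for any $G$. Conversely, if $G=0$ and $q$ solves \eqref{cc}, then $b=F\int_0^tF^{-1}q$ solves \eqref{jac}.

\section{From the leading order system to an exact flow}\label{sec3}

In this section $L$ is larger than an absolute constant, and
\begin{equation}\label{par}
K=e^{L^{3/4}},\qquad h=e^L,\qquad k=e^{L^2}.
\end{equation}
Thus $K^C=h^{o(1)}$ and $h^C=k^{o(1)}$ as $L\to\infty$. With $\varrho=1-h^{-2}$, define
\[
f(\phi)=\frac{1-\varrho}{\varrho}\sum_{l\ge1}\varrho^l\frac{\sin l\phi}l,\qquad
\varphi(a,\phi)=\exp\Big(-h^5\Big(4-\cos\phi-\sum_{i=1}^3\cos a_i\Big)\Big),
\]
and $\varphi^\sharp(a)=\varphi(a,kn_0\cdot a)$. The functions $f,f'$ are bounded by $C$ on $|\im\phi|\le h^{-2}/2$. Together with the positivity of the Poisson kernel, this gives, for real $\phi$,
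\begin{equation}\label{prof}
f'(0)=1,\qquad-h^{-2}\le f'\le1,\qquad|f''|\le Ch^2 .
\end{equation}

\begin{prop}\label{wave}
Let $(X,G)$ be a $K$-flow on $[0,S]$ with $S^2H\le I$. Let $n_0\in k^{-1}\Z^3$ with $K^{-1}\le|n_0|\le K$, let $K^{-1}\le t_*<S$, and let $g:[0,S]\to(0,1]$ be continuous, and constant on $[0,t_*]$. Assume the following at the label $a=0$.
\begin{enumerate}
\item[(H1)] Every solution $y$ of \eqref{jac} satisfies $|y(t)|+|\dot y(t)|\le K\frac{g(t)}{g(s)}(|y(s)|+|\dot y(s)|)$ for $t_*\le s\le t\le S$.
\item[(H2)] $(b_*,\varpi_*)$ solves \eqref{jac}, with $b_*(0)=0$ and $|b_*(t_*)|\le Kg(t_*)$. At each time, either $g\le1/k$ or $\varpi_*\le-g/K$.
\end{enumerate}
Let $\dd$ be a unit vector and $r(t)$ a smooth function with $|r|\le k^{-4}g$.

Then there are a $k^4$-flow $(X^+,G+G')$ on $[0,S]$ and solutions $(b,\varpi)$ of \eqref{jac} for all labels, equal to $(b_*,\varpi_*)$ at $a=0$, such that for real $a$ and $0\le i\le2$,
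\begin{gather}
|\pa_t^ib|+|\varpi|+h^{-1}|\na\pa_t^ib|\le K^Cg,\qquad|\pa_t^i(X^+-X)|\le k^{-2/3},\qquad|(F^+)^{\pm1}|,\,|M^+|\le h^2,\label{w1}\\
M^+=M+hf'\,q\otimes n+O(k^{-1/6}),\qquad H^+=H+hf'\varpi\,n\otimes n+O(k^{-1/6}),\label{w2}\\
H^+\le H+h^{-1/2}I,\label{w3}\\
\|\dot X^+(0)-\dot X(0)\|_{C^N}\le C_N\big(h^{3N}k^{-1/2}+k^{2N+1}g(0)\big)\qquad(N\ge0),\label{w4}\\
\big|G'+r\,\dd\,\big(\dd\cdot(F^+)^{-T}\na\varphi^\sharp\big)\big|\le|r|e^{-k^c},\qquad\|G'(t)\|_{C^1}\le k^3|r|.\label{w5}
\end{gather}
Here $f'=f'(kn_0\cdot a)$ and $q=\dot b-Mb$. The time derivative of the error in $M^+$ is also $O(k^{-1/6})$.
\end{prop}

\subsection{The linear problems}
Let $|a|$ denote the distance from $\operatorname{Re}a$ to $2\pi\Z^3$. For a sufficiently large fixed power $K'$ of $K$, define
\[
\mathsf w(t,a)=g(t)\exp\big((K'(t-t_*)_+-h)|a|\big).
\]
Then $ge^{-h|a|}\le\mathsf w\le ge^{-h|a|/2}\le1$, and $\mathsf w$ changes by a bounded factor when $a$ moves by $1/h$.

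\begin{lem}\label{osc}
For $|\im a|\le K^{-C}$, the system $\ddot y+Hy+\varpi n=\mathsf f$, $n\cdot y=\mathsf c$ on $[0,S]$ has a linear solution operator, holomorphic in $a$, such that $y(0)=0$ if $\mathsf c(0)=0$, and
\[
\sup_t\frac{|y|+|\dot y|+|\ddot y|+|\varpi|}{\mathsf w}\le K^C\sup_t\frac{|\mathsf f|+|\mathsf c|+|\dot{\mathsf c}|+|\ddot{\mathsf c}|}{\mathsf w}.
\]
Moreover, $(b_*,\varpi_*)$ extends to a holomorphic periodic family $(b^\flat,\varpi^\flat)$ of solutions of \eqref{jac}, with $b^\flat(0,a)=0$ and $|\pa_t^ib^\flat|+|\varpi^\flat|\le K^Ce^{h|a|}\mathsf w$ for $i\le2$.
\end{lem}

\begin{proof}
Write $y=\mathsf c\,n/(n\cdot n)+Fz$ with $z$ in the fixed plane $n_0^\perp$, and let $\Pi$ be the orthogonal projection onto this plane. Applying $\Pi F^T$ removes $\varpi$. It leaves a second order ODE for $z$ with left side $\Pi F^T(\pa_t^2+H)Fz$. The coefficients, their gradients in $a$, and the inverse of the leading coefficient $\Pi F^TF\Pi$ are bounded by $K^C$. The multiplier $\varpi$ is recovered from the $n$-component of the equation.

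On $[0,t_*]$ we impose $z(0)=z(t_*)=0$. For real $a$, \eqref{coer} and the Lax--Milgram lemma give a unique solution with an $H^1$ bound. The ODE then shows that the solution operator has norm at most $K^C$ from $C^0$ to $C^2$. A Neumann series extends this to $|\im a|\le K^{-C}$. On this interval $\mathsf w$ does not depend on $t$.

On $[t_*,S]$ we continue by the initial value problem. The coefficients differ from those at $a=0$ by at most $K^C(|a|+|\im a|)$. By (H1), Duhamel's formula and Gronwall's inequality, the propagator from $s$ to $t$ is bounded by $K^C\frac{g(t)}{g(s)}e^{K'|a|(t-s)}=K^C\mathsf w(t,a)/\mathsf w(s,a)$, once the strip is narrower than $1/K'$. This proves the estimate.

For $b^\flat$, solve the homogeneous equation in the same way, with $z(0)=0$ and $z(t_*)=F(t_*,0)^{-1}b_*(t_*)$.
\end{proof}

\begin{lem}\label{mean}
Let $0<\delta<\rho\le h^{-3}$. Suppose that $\mathsf f,\mathsf c,\dot{\mathsf c},\ddot{\mathsf c}$ are holomorphic and bounded by one on $|\im a|<\rho$, and that $\int\mathsf c\,da=0$. The system $\ddot Y+HY+\na_xQ=\mathsf f$, $\dv_xY=\mathsf c$ has a solution, linear in the data and independent of $\rho,\delta$, with $Y(0)=0$ if $\mathsf c(0)=0$, and
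\[
|Y|+|\dot Y|+|\ddot Y|+|Q|\le K^C\delta^{-3}\qquad\text{on }|\im a|<\rho-\delta .
\]
\end{lem}

\begin{proof}
Write $Y=F(\na\Delta^{-1}\mathsf c+z)$ with $\dv z=0$. We must invert $\mathcal Lz=\mathbb PF^T(\pa_t^2+H)Fz$ on $\mathbb PL^2$, and we impose $z(0)=z(S)=0$. By \eqref{coer}, the associated form is coercive on $H^1_0(0,S;\mathbb PL^2)$. The leading coefficient $\mathbb PF^TF\mathbb P$ has an inverse on $\mathbb PL^2$ of norm at most $K^C$. As before, $\mathcal L^{-1}$ has norm at most $K^C$ from $C^0_tL^2$ to $C^2_tL^2$.

Let $\mathcal L_\zeta$ be the operator with coefficients translated by $\zeta\in\mathbb C^3$. It is holomorphic in $\zeta$, and by a Neumann series its inverse obeys the same bound for $|\im\zeta|<\rho$. For real $\zeta$, the problem with translated coefficients and data is solved by $z(t,\cdot+\zeta)$. So $\zeta\mapsto z(\cdot,\cdot+\zeta)$ extends holomorphically to $|\im\zeta|<\rho$, with norm at most $K^C$ in $C^2_tL^2$. The $l$-th Fourier coefficients of $z,\dot z,\ddot z$ are therefore bounded by $K^Ce^{-\rho|l|}$. The same holds for $Q$, which is defined by $\na Q=F^T(\mathsf f-\ddot Y-HY)$. Summing the Fourier series finishes the proof.
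\end{proof}

Both solution operators preserve reality and smoothness in $t$.

\subsection{Constructing an approximate solution}
Set $(b,\varpi)=\chi\,(b^\flat,\varpi^\flat)$, where $\chi=\exp(-h^2\sum_i(1-\cos a_i))$. On $|\im a|\le1/h$ we have $|\chi|\le Ce^{-h|a|}$, so
\begin{equation}\label{bb}
|\pa_t^ib|+|\varpi|\le K^C\mathsf w\qquad(i\le2).
\end{equation}
With Cauchy's estimate, this gives the first bound in \eqref{w1}. Likewise $|\varphi|\le Ce^{-h|a|}$ when $|\im a|,|\im\phi|\le h^{-3}$. In \eqref{nonl} we take
\begin{equation}\label{Gp}
G'=-r\,\dd\,\big(\dd\cdot\cof(F+\na_kZ)\na_k\varphi\big).
\end{equation}

A bar denotes the mean in $\phi$, a tilde the remaining part, and $\pa_\phi^{-1}$ the primitive with zero mean. We write
\[
Z=k^{-1}\tilde Y+k^{-3/4}\bar Y,\qquad Q=k^{-3/2}\tilde Q+k^{-3/4}\bar Q .
\]
With an auxiliary multiplier $\tilde\varpi$, the system \eqref{two} becomes
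\begin{align}
\pa_t^2\tilde Y+H\tilde Y+\tilde\varpi n&=k\tilde{\mathsf f}-k^{-1/2}\na_x\tilde Q,&n\cdot\tilde Y&=\pa_\phi^{-1}(\tilde{\mathsf c}-k^{-1}\dv_x\tilde Y),\label{s1}\\
\pa_t^2\bar Y+H\bar Y+\na_x\bar Q&=k^{3/4}(\bar{\mathsf f}-\bar{\mathsf s}\,n),&\dv_x\bar Y&=k^{3/4}\bar{\mathsf c},\label{s2}\\
\tilde Q&=\pa_\phi^{-1}(k^{-1/2}\tilde\varpi-k^{1/2}\tilde{\mathsf s}).\label{s3}
\end{align}
For $\YY=(\tilde Y,\tilde Q,\bar Y,\bar Q)$, let $\|\YY\|_\rho$ be the supremum, over $t\in[0,S]$ and $|\im a|,|\im\phi|<\rho$, of
\[
\mathsf w^{-1}\Big(|\tilde Q|+\sum_{i\le2}|\pa_t^i\tilde Y|\Big)+|\bar Q|+\sum_{i\le2}|\pa_t^i\bar Y| .
\]
Define a map $\Phi$ as follows. Evaluate the right sides of \eqref{s1} and \eqref{s2} at $\YY$. Solve \eqref{s1} by Lemma \ref{osc}, and add the homogeneous solution $hf(\phi)(b,\varpi)$. Solve \eqref{s2} by Lemma \ref{mean}, which applies because $\int\bar{\mathsf c}\,da=0$. Finally use \eqref{s3}, with the new $\tilde\varpi$ and the old $\tilde{\mathsf s}$.

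Let $\|\YY\|_\rho\le h^2$ and $0<\delta<\rho\le h^{-3}$. The quantities in \eqref{nonl} and \eqref{Gp} are polynomials in $\YY$ and its derivatives. By Cauchy's estimate, on the strip of width $\rho-\delta/2$ they have the following sizes, up to a factor $\delta^{-C}$:
\[
\begin{array}{c|c|c|c|c|c|c}
G'&\tilde B,\ \pa_t^2\tilde Z&\bar B,\ \pa_t^2\bar Z&\tilde{\mathsf f}&\bar{\mathsf f}&\tilde{\mathsf s},\ \tilde{\mathsf c}&\bar{\mathsf s},\ \bar{\mathsf c}\\\hline
k^{-3}\mathsf w&k^{-1}\mathsf w&k^{-3/4}&k^{-7/4}\mathsf w&k^{-3/2}&k^{-3/4}\mathsf w&k^{-1}
\end{array}
\]
The bounds on $\mathsf c$ include two time derivatives. Each term in a tilde quantity contains a factor that depends on $\phi$, and that factor supplies $\mathsf w$. For the last column, note that $kZ_\phi=\tilde Y_\phi$ has zero mean in $\phi$. It contributes to a mean only when multiplied by another factor that depends on $\phi$, and such a factor is $O(k^{-1})$.

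Thus the right sides of \eqref{s1}--\eqref{s3} are all $O(k^{-1/4}\delta^{-C})$ in the relevant norms, and the same count applies to differences. With $\YY^0=(hfb,0,0,0)$, which has norm at most $h^2/2$, we obtain
\[
\|\Phi(\YY)-\YY^0\|_{\rho-\delta}\le k^{-1/4}\delta^{-C},\qquad\|\Phi(\YY)-\Phi(\YY')\|_{\rho-\delta}\le k^{-1/4}\delta^{-C}\|\YY-\YY'\|_\rho
\]
whenever $\|\YY\|_\rho,\|\YY'\|_\rho\le h^2$.

Let $N_*=\lceil k^c\rceil$ and $\delta=h^{-3}/(4N_*)$, with $c$ so small that $k^{-1/4}\delta^{-C}\le k^{-1/5}$. The iterates $\YY^{i+1}=\Phi(\YY^i)$ satisfy
\[
\|\YY^{i+1}-\YY^i\|_{h^{-3}-(i+1)\delta}\le k^{-(i+1)/5}\qquad(0\le i\le N_*),
\]
and by induction $Z(0)=0$ for each of them. We stop at $\YY^{N_*}$, which is within $2k^{-1/5}$ of $\YY^0$. It solves \eqref{two} up to errors of size $k^{C-N_*/5}$.

Now put $\phi=kn_0\cdot a$ and $X^{\rm ap}=X+Z$, and regard \eqref{Gp} from here on as a fixed function of $(t,a)$. It has zero mean by Piola's identity. On $|\im a|\le k^{-2}$, the pair $(X^{\rm ap},G+G')$ satisfies \eqref{lag} up to errors bounded in $C^2_a$ by $e^{-3k^c}$. For the determinant this bound includes two time derivatives.

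\subsection{The exact solution}
As in \cite{EM}, we treat \eqref{lag} as an ODE. We use the space $C^{1,\epsilon}$ with a small absolute $\epsilon>0$, in which the frequency $k$ costs only $k^\epsilon$. For complex $X-a$ and $W$ in $C^{1,\epsilon}$, let
\[
\mathcal D_XW=\cof F:\na W,\qquad\mathcal C_XW=\Big(\sum_i\na W_i\times\na X_i,\ \int F^TW\Big).
\]
Then $\pa_t\det F=\mathcal D_X\dot X$ and $\pa_t(\mathcal C_X\dot X)=\mathcal C_X\ddot X$. Also $\mathcal C_XW=0$ exactly when $F^TW$ is a gradient. The operator $\mathcal T_X=(\mathcal D_X,\mathcal C_X)$ is polynomial in $F$. Its values lie in a fixed Banach space, namely the triples consisting of a mean-zero $C^\epsilon$ function, a mean-zero divergence-free $C^\epsilon$ field, and a vector. Where $\mathcal T_X$ is invertible, \eqref{lag} with $X(0,a)=a$ is equivalent to
\begin{equation}\label{ode}
\dot X=\mathcal T_X^{-1}(0,\Omega),\qquad\dot\Omega=\mathcal C_X(G+G').
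\end{equation}

Suppose $X$ is real and smooth with $\frac12\le\det F\le2$, and write $W=w\circ X$. The first two components of $\mathcal T_XW=(g_1,g_2,g_3)$ read
\[
\dv w=(g_1/\det F)\circ X^{-1},\qquad\curl w=(Fg_2/\det F)\circ X^{-1}.
\]
The right sides have zero mean and the second is divergence-free. Since $\int F=I$, the third component fixes the additive constant in $w$. Schauder estimates on the flat torus give $\|\mathcal T_X^{-1}\|\le C_\epsilon(1+\|F\|_{C^\epsilon})^C$, with an exponent independent of $\epsilon$.

By interpolation, $\pa_t^iF^{\rm ap}$ for $i\le2$ and $\na(G+G')$ have $C^\epsilon$ norm at most $k^{2\epsilon}$. Let $\Omega^{\rm ap}=\mathcal C_{X^{\rm ap}}\dot X^{\rm ap}$. By a Neumann series, the vector field in \eqref{ode} is holomorphic, with Lipschitz constant at most $k^{C\epsilon}$, on a complex ball of radius $k^{-C\epsilon}$ about $(X^{\rm ap},\Omega^{\rm ap})(t)$. Fix $\epsilon$ so that $C\epsilon<\min(c,1)/2$.

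Translate $(X^{\rm ap},\Omega^{\rm ap})$ and the force by $\zeta\in\mathbb C^3$ with $|\im\zeta|\le k^{-3}$. The result is within $k^{-1}h^C$ of a real translate, so the same bounds hold around it. Solve the translated system \eqref{ode} with the initial value of the translated approximate solution. By Gronwall's inequality, the solution exists on $[0,S]$ and stays within
\[
k^Ce^{-3k^c}\exp(k^{C\epsilon})\le e^{-2k^c}
\]
of the approximate one. The first equation in \eqref{ode} and its time derivative give the same bound for $\dot X$ and $\ddot X$. The solution is holomorphic in $\zeta$. By uniqueness, for real $\zeta$ it is the translate of the solution $X^+$ obtained at $\zeta=0$. Hence $X^+$ is holomorphic on $|\im a|<k^{-3}$, and $\dot X^+(0)=\mathbb P\dot X^{\rm ap}(0)$. Finally we subtract $t\int\dot X^+(0)=O(k^{-3/4})$ from $X^+$. This preserves \eqref{lag} and produces a $k^4$-flow.

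\begin{proof}[Completion of the proof of Proposition \ref{wave}]
The bound on $X^+-X$ and \eqref{w5} follow from the sizes of $Z$ and $G'$. For \eqref{w4}, each derivative costs $Ch^3$ on $\bar Y$ and at most $k^2$ on $\tilde Y$, and $\tilde Y$ carries the factor $\mathsf w(0,a)\le g(0)$. One extra derivative accounts for $\mathbb P$.

With two time derivatives, we have
\[
F^+=F+hf'\,b\otimes n_0+O(k^{-1/5}h^C)=(I+hf'\,b\otimes n)F+O(k^{-1/5}h^C).
\]
Since $n\cdot b=0$, the inverse of $I+hf'b\otimes n$ is $I-hf'b\otimes n$. Up to $O(k^{-1/6})$ it follows that
\begin{align*}
M^+&=(M+hf'\dot b\otimes n)(I-hf'b\otimes n)=M+hf'(\dot b-Mb)\otimes n,\\
H^+&=(H-hf'\ddot b\otimes n)(I-hf'b\otimes n)=H-hf'(\ddot b+Hb)\otimes n .
\end{align*}
This gives \eqref{w2} and the rest of \eqref{w1}.

It remains to prove \eqref{w3}. Where $\varpi\le0$, \eqref{prof} gives $hf'\varpi|n|^2\le K^C/h$. If $|a|\le h^{-1/2}$ and $g>1/k$, then $|\varpi^\flat-\varpi_*|\le K^Ch^{-1/2}g$ by Cauchy's estimate, so $\varpi<0$ by (H2). At all other points \eqref{bb} gives $|\varpi|\le K^C(k^{-1}+e^{-\sqrt h/2})$. In every case $hf'\varpi|n|^2\le\frac12h^{-1/2}$.
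\end{proof}

\section{Amplification and construction of the initial data}\label{sec4}

\subsection{The parameters}
After an approximation and a translation, we may assume that $\bar u$ is a trigonometric polynomial with $\na\bar u(0)\ne0$. For small $T<\min(\varepsilon,\frac12)$, its Euler solution is analytic in space on $[0,2T]$ \cite{BB}. It defines a flow $(X_0,0)$ with $8T^2H_0\le I$. We fix $T$ in Section \ref{first}, and then choose $L_1$ large. Let $L_{j+1}=L_j^4$, define $K_j,h_j,k_j$ by \eqref{par}, and set
\[
\Lambda_j=L_j^3,\qquad\epsilon_j=k_j^{-1000},\qquad t_0=2T,\qquad t_j=T+L_j^9/h_j\quad(j\ge1).
\]
Note that $k_j^C\le K_{j+1}$. From now on, $o(1)$ denotes a quantity that tends to zero as $L_1\to\infty$, uniformly in $j$.

We next prescribe a function $D$ that will measure the energy deficit. Fix a smooth non-decreasing $\vartheta$ with $\vartheta=0$ on $(-\infty,\frac13]$ and $\vartheta=1$ on $[\frac23,\infty)$. Define $D$ on $(T,t_1]$ by
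\[
\log D(t)=\log\epsilon_{j+1}+\vartheta\Big(\frac{t-t_{j+1}}{t_j-t_{j+1}}\Big)\log\frac{\epsilon_j}{\epsilon_{j+1}},\qquad t\in I_j:=[t_{j+1},t_j].
\]
Then $D$ is smooth. Since $\log(1/\epsilon_{j+1})=1000L_j^8$, on $I_j$ we have
\begin{equation}\label{Dp}
\epsilon_{j+1}\le D\le\epsilon_j,\qquad0\le\dot D\le o(1)h_jD,\qquad|\ddot D|\le h_j^2D .
\end{equation}

For $j\ge1$ we construct $(X_j,G_j)$ on $[0,t_{j-1}]$ by applying Proposition \ref{wave} to $(X_{j-1},G_{j-1})$, with $L=L_j$ and $S=t_{j-1}$. The objects of this step carry the index $j$. By \eqref{w3}, $4T^2H_j\le I$ for all $j$, so the hypothesis on the pressure Hessian always holds.

The induction hypothesis is that, in some orthonormal basis $\ee_1,\ee_2,\ee_3$ depending on $j$,
\begin{equation}\label{geo}
q_j\otimes n_j=\ee_2\otimes\ee_1,\qquad M_{j-1}\ee_2\in\alpha_j(\ee_1+\sigma_j\ee_3)+\R\ee_2\qquad\text{at }(t,a)=(T,0),
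\end{equation}
where $\sigma_j\Lambda_{j+1}^4$ and $\alpha_j/\alpha_0$ lie in $[\frac12,2]$, and $\alpha_0>0$ is fixed below. This condition involves only $X_{j-1}$ and the choice of $n_0,b_*$. Once they are chosen, we take
\begin{equation}\label{rj}
\dd_j=\frac{\ee_2-\ee_1}{\sqrt2},\qquad r_j=\frac{\dot D\,\mathbf 1_{I_j}}{h_j\int\varphi_j^\sharp}.
\end{equation}
Since $\varphi_j^\sharp\ge\frac12$ for $|a|\le k_j^{-1.1}$, we have $\int\varphi_j^\sharp\ge k_j^{-4}$ and $0\le r_j\le k_j^4D$. The condition on $r$ therefore holds provided that $g\ge\frac12$ for $t\ge T$. The new force $G_j'$ is supported in the middle third of $I_j$. In particular, $G_{j-1}=0$ on $[0,t_j]$, and no force acts before time $T$.

\subsection{The first layer}\label{first}
The matrix $\na\bar u(0)$ is nonzero and trace-free, so some unit vector $\ee_2$ is not an eigenvector of it. Let $\alpha_0$ be the length of the component of $M_0(T,0)\ee_2$ orthogonal to $\ee_2$. It stays bounded away from zero as $T\to0$. Choose $\ee_1,\ee_3$ so that this component is a positive multiple of $\ee_1+\Lambda_2^{-4}\ee_3$.

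Solve \eqref{cc} at $a=0$ with $n(T)=\ee_1$ and $q(T)=\ee_2$. Then $\varpi(T)=-2\alpha_0+o(1)$, and $\dot\varpi$ is bounded independently of $T$. We fix $T$ so small that $\varpi\le-\alpha_0$ on $[0,2T]$. Round $n_0$ to the lattice $k_1^{-1}\Z^3$, and adjust $q(T)$ so that $n\cdot q=0$ and $|n||q|=1$ at time $T$. This changes the basis and the coefficients by $O(1/k_1)$, so \eqref{geo} holds for $j=1$. For large $L_1$, (H1) and (H2) hold with $g=1$, $t_*=T$ and $b_*=F_0\int_0^tF_0^{-1}q$.

\subsection{Amplification of the next layer}
The next lemma is our version of the amplification step of \cite{OAI,ABC}. Here every layer reaches its target strength at the same time $T$.

\begin{lem}\label{amp}
Suppose that $X_j$ has been constructed and \eqref{geo} holds. There exist $n_0,t_*,g,b_*$ satisfying the hypotheses of Proposition \ref{wave} for $X_j$, with $L=L_{j+1}$ and $S=t_j$, such that
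\[
g(0)=e^{-\Lambda_{j+1}},\qquad g\ge\tfrac12\ \text{ on }[T,t_j],\qquad0<T-t_*\le h_j^{-1/3}.
\]
Moreover, \eqref{geo} holds for $j+1$, with $\alpha_{j+1}=\alpha_j(1+O(\Lambda_{j+1}^{-4}))$.
\end{lem}

Since $\sum_j\Lambda_j^{-4}=o(1)$, the ratio $\alpha_j/\alpha_0$ remains in $[\frac12,2]$, and the induction closes.

\begin{proof}
Everything is evaluated at $a=0$. Write $h=h_j$, $\alpha=\alpha_j$, $\sigma=\sigma_j$, $\Lambda=\Lambda_{j+1}$ and $M=M_{j-1}$. Define
\[
\gamma=\sqrt{2\alpha h},\qquad\tau=\tau_1+\gamma(t-T),\qquad P=\frac{\sigma\tau^2}2,\qquad s=-\frac2{\sigma\tau},
\]
where $\tau_1>0$ is fixed by $P(\tau_1)=\Lambda_{j+2}^4$. A prime denotes $d/d\tau$, so $s'=1/P$. Let $t_*$ be the time at which $s=-\Lambda$, and let $\tau_0=2/(\sigma\Lambda)$ be the corresponding value of $\tau$. For $\tau\ge\tau_0$ we have $\tau\ge\Lambda^3$ and $P\ge\Lambda^2$. Set $g=e^s$ for $t\ge t_*$, and $g=e^{-\Lambda}$ for $t\le t_*$.

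We work on the window $\tau\ge\tau_0-1$, $t\le t_j$. There $\tau\le\tau_1+1$, and $\tau_1$ is bounded by a power of $L_j$. The displayed properties of $g$ and $t_*$ follow. We write $O(\eta)$ for quantities bounded by $h^{-1/2+o(1)}$, so that $|t-T|=O(\eta)$ on the window.

\emph{Step 1: The wave vector.}
Let $m,q,\varpi_j$ be the wave vector, velocity amplitude and multiplier of layer $j$. The scaling $(m,q,\varpi_j)\mapsto(m/\lambda,\lambda q,\lambda^2\varpi_j)$ preserves \eqref{cc} and \eqref{w2}. So we may assume that $m(T)=\ee_1$ and $q(T)=\ee_2$. Since $G_{j-1}=0$ on the window, \eqref{cc} holds there, and $\varpi_j(T)=-2\alpha$. The quantities $M,m,q,\varpi_j$, their time derivatives, and $H_{j-1}$ are bounded by $K_j^C=h^{o(1)}$. By \eqref{w2},
\begin{equation}\label{MH}
M_j=M+hq\otimes m+O(k_j^{-1/6}),\qquad\gamma^{-2}H_j=-\ee_1\otimes\ee_1+O(\eta).
\end{equation}

The new wave vector solves $\dot n=-M_j^Tn$. Put $\nu=-h\gamma^{-1}q\cdot n$. Up to the negligible error in \eqref{MH},
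\[
\dot n=-M^Tn+\gamma\nu m,\qquad\frac d{dt}(q\cdot n)=-(2Mq+\varpi_jm)\cdot n .
\]
By \eqref{geo}, $2Mq+\varpi_jm=2\alpha\sigma\ee_3+O(h^{o(1)})q+O(\eta)$. Therefore
\[
n'=\nu\ee_1+O(\eta)(|n|+|\nu|),\qquad\nu'=\sigma\,\ee_3\cdot n+O(\eta)(|n|+|\nu|).
\]
Without the errors this system is nilpotent, and $(\ee_3+P\ee_1,P')$ is a solution. We prescribe $n(T)=\ee_3+P(\tau_1)\ee_1-\gamma h^{-1}P'(\tau_1)\ee_2$, and then round $n_0=F_j(T,0)^Tn(T)$ to $k_{j+1}^{-1}\Z^3$. By \eqref{w1}, the rounding error is negligible and $K_{j+1}^{-1}\le|n_0|\le K_{j+1}$. Duhamel's formula, and one differentiation of the equation for $\dot n$, give
\begin{equation}\label{nn}
n=\ee_3+P\ee_1+O(\eta)\qquad\text{in }C^2_\tau .
\end{equation}

\emph{Step 2: The amplitude.}
Apply the Gram--Schmidt process to $n$, $\ee_1-P\ee_3$, $\ee_2$. This gives an orthonormal basis of $n^\perp$ with
\[
\ff_1=\frac{\ee_1-P\ee_3}{\sqrt{1+P^2}}+O(\eta),\qquad\ff_2=\ee_2+O(\eta)\qquad\text{in }C^2_\tau .
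\]
Write a solution of \eqref{jac} as $y=W_1\ff_1+W_2\ff_2$. By \eqref{MH}, up to terms $O(\eta)(|W|+|W'|)$,
\begin{equation}\label{model}
W_1''=\Big(\frac1{1+P^2}+\frac{P'^2}{(1+P^2)^2}\Big)W_1,\qquad W_2''=0 .
\end{equation}
For $\tau\ge\tau_0$, the substitution $W_1=\tau\Psi(s)$ turns the first equation into
\begin{equation}\label{Psi}
\Psi_{ss}=\Big(\frac{P^2}{1+P^2}+\frac{P^2P'^2}{(1+P^2)^2}\Big)\Psi=\big(1+O(\Lambda^{-4})\big)\Psi,\qquad-\Lambda\le s<0 .
\end{equation}
So the propagator of \eqref{model} from $\tilde s$ to $s\ge\tilde s$ is at most $h^{o(1)}e^{s-\tilde s}$. By Duhamel's formula with the weight $e^s$, the true propagator differs from it by $O(\eta)e^{s-\tilde s}$. This proves (H1).

\emph{Step 3: The growing solution.}
For $\mathsf y\perp n(t_*)$, minimize $\int_0^{t_*}(|\dot y|^2-y\cdot H_jy)$ over paths with $y\perp n$, $y(0)=0$ and $y(t_*)=\mathsf y$. By \eqref{coer} there is a unique minimizer, and it solves \eqref{jac}. The minimum is a nonnegative quadratic form in $\mathsf y$. By integration by parts, the associated bilinear form is $(\mathsf y,\tilde{\mathsf y})\mapsto\tilde{\mathsf y}\cdot\dot y(t_*)$. The competitors $(\tau-\tau_0+1)_+(c_1\ff_1+c_2\ff_2)$ show that its norm is at most $C\gamma$. Taking $\mathsf y=\ff_1(\tau_0)$, we obtain a solution $y$ with $y(0)=0$ and
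\[
W_1=1,\qquad W_2=0,\qquad0\le W_1'\le C,\qquad|W_2'|\le C\qquad\text{at }\tau_0 .
\]

Let $\bar W=\tau\Psi$ solve the first equation in \eqref{model} exactly, with these data. The function $\zeta=\Psi_s/\Psi=P(\bar W'/\bar W-1/\tau)$ satisfies
\[
\zeta_s=1-\zeta^2+O(\Lambda^{-4}),\qquad\zeta(-\Lambda)\ge-P(\tau_0)/\tau_0=-1/\Lambda .
\]
Comparison with the $\tanh$ and $\coth$ solutions gives $\bar W\ge ce^{s+\Lambda}$, and $\zeta=1+O(\Lambda^{-4})$ for $s\ge-\Lambda/2$.

In the rest of the proof $s\ge-\Lambda/2$, so that $\bar W\gg h$. Put $V=\bar W/\sqrt{1+P^2}>0$ and $\kappa=V'/V$. By Step 2,
\begin{equation}\label{yy}
y=V(\ee_1-P\ee_3)+O(\eta)V,\qquad y'=V\big(\kappa\ee_1-(P\kappa+P')\ee_3\big)+O(\eta)V .
\end{equation}
Differentiate $n\cdot y=0$ twice and use \eqref{MH} and \eqref{nn}. The multiplier $\varpi$ of $y$ then satisfies
\[
\gamma^{-2}|n|^2\varpi=2n'\cdot y'+n''\cdot y-\gamma^{-2}n\cdot H_jy=V\big(P+\sigma+2\kappa P'+O(\eta)\big).
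\]
Since $|\kappa|\le C(\tau^{-1}+P^{-1})$ and $P'=2P/\tau$,
\begin{equation}\label{sgn}
P+\sigma+2\kappa P'=P\big(1+O(\Lambda^{-4})\big).
\end{equation}
Hence $\varpi\ge h^{1-o(1)}e^{s+\Lambda}$. The velocity amplitude $\mathsf q=\dot y-M_jy$ equals $-hV(\ee_2+O(\eta))$ at time $T$. Set
\[
b_*=-\frac{y}{|n(T)||\mathsf q(T)|}.
\]
The denominator is $h^{1+o(1)}e^\Lambda$. Since $g\le1/k_{j+1}$ at all earlier times than those considered here, (H2) holds.

\emph{Step 4: The new geometry.}
We work at $t=T$. Let $x=\dot y-My=\gamma y'+O(h^{o(1)})V$ and $y_1=\ee_1\cdot y$. Up to the negligible error in \eqref{MH}, we have $\mathsf q=x-hy_1\ee_2$ and
\[
M_j\mathsf q=M\mathsf q+h(\ee_1\cdot x)\ee_2=M\mathsf q+\frac{\ee_1\cdot x}{y_1}(x-\mathsf q).
\]
The new basis begins with $\ee_1^+=n/|n|$ and $\ee_2^+=-\mathsf q/|\mathsf q|=\ee_2+O(\eta)$. Using \eqref{geo}, \eqref{yy} and $\gamma^2=2\alpha h$, we find
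\[
M_j\ee_2^+\in\alpha\Big[(1-2\kappa^2)\ee_1+\big(\sigma+2\kappa(P\kappa+P')\big)\ee_3\Big]+O(\eta)+\R\ee_2^+ .
\]
The scalar product of the bracket with $\ee_3+P\ee_1$ is the quantity in \eqref{sgn}. This gives $\alpha_{j+1}=\alpha(1+O(\Lambda^{-4}))$. Its scalar product with $\ee_1-P\ee_3$ is
\[
1-\sigma P-2\kappa\big((1+P^2)\kappa+PP'\big)=1-2(\bar W'/\bar W)^2-2\zeta^2=-1+O(\Lambda^{-4}),
\]
where we used $\kappa=\bar W'/\bar W-PP'/(1+P^2)$, $\sigma P=2P^2/\tau^2$ and $PP'=2P^2/\tau$. With the right sign of $\ee_3^+$, this gives $\sigma_{j+1}=(1+o(1))/P(\tau_1)=(1+o(1))\Lambda_{j+2}^{-4}$.
\end{proof}

\subsection{The solution up to time $T$}
Let $U_j=\dot X_j\circ X_j^{-1}$. By \eqref{w1} and the definition of a $k_j^4$-flow, on $[0,t_{j-1}]$ we have
\begin{equation}\label{Uj}
|U_j-U_{j-1}|\le k_j^{-1/2},\qquad|U_j|\le C,\qquad|\na_{t,x}U_j|\le Ch_j^2,\qquad|\na^2U_j|\le k_j^C .
\end{equation}
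By interpolation, $\sum_j\sup_t\|U_j-U_{j-1}\|_{C^{\theta'}}$ is finite for every $\theta'<1$, and tends to zero as $L_1\to\infty$. By \eqref{w4} and Lemma \ref{amp}, $U_j(0)$ converges in $C^\infty$ to a field $u_0$, and $\|u_0-\bar u\|_{C^\theta}<\varepsilon$.

On $[0,T]$ each $U_j$ solves the unforced equations. So the limit $u$ is a solution of \eqref{euler} with energy $E_0$, and it lies in $C([0,T];C^{\theta'})$ for all $\theta'<1$. Fix $T''<T$. For large $j$ we have $g_j=e^{-\Lambda_j}$ on $[0,T'']$, so \eqref{w1} and \eqref{w2} show that $\na U_j$ is uniformly bounded there. The usual energy estimates then bound $U_j$ in every Sobolev space. Hence $u$ is the classical solution on $[0,T)$.

\section{The inverse cascade after time $T$}\label{sec5}

\subsection{Growth of the energy deficit}
On $I_j$ the flows $X_j$ and $X_{j+1}$ are both defined, and both are driven by $G_j'$ alone. On this interval we set
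\begin{equation}\label{vdef}
v=(1-\vartheta_j)U_{j+1}+\vartheta_jU_j,\qquad\vartheta_j=\vartheta\big(k_{j+1}^{1/4}D\big),\qquad A=r_j\,\varphi_j^\sharp\circ X_j^{-1}\ge0,\qquad\dd=\dd_j .
\end{equation}
We have $v=U_{j+1}$ on the first third of $I_j$ and $v=U_j$ on the last third. So $v$ is smooth on $(T,t_1]\times\T$. The cutoff $\vartheta_j$ removes layer $j+1$ when $D$ is comparable to $k_{j+1}^{-1/4}$.

\begin{prop}\label{sub}
There are a smooth pressure $p$ and a smooth symmetric trace-free $\cE$ on $(T,t_1]\times\T$ such that
\begin{gather}
\pa_tv+\dv(v\otimes v+A\,\dd\otimes\dd+\cE)+\na p=0,\label{v0}\\
E(v)=E_0-\big(\tfrac12+o(1)\big)D,\qquad\int A=o(1)D,\label{v1}\\
|v|\le C,\qquad|\na_{t,x}v|\le D^{-0.01},\qquad|\na^2v|\le D^{-C},\qquad A+|\na_{t,x}A|\le D^{0.99},\label{v2}\\
\|\cE\|_{C^{1/200}}\le CD^{1+1/2000}.\label{v3}
\end{gather}
Both $A$ and $\cE$ vanish outside the middle thirds of the intervals $I_j$. As $t\downarrow T$, $v(t)\to u(T)$ in $C^{1/3}$, and $p(t)$ converges uniformly.
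\end{prop}

\begin{proof}
\emph{Step 1: The work done by the force.}
Let $t\in I_j$. Suppose that $|a|$ and the distance from $k_jn_0\cdot a$ to $2\pi\Z$ are both at most $h_j^{-9/4}$. Then $f'=1+o(1)$ by \eqref{prof}. Also $q_j\otimes n_j=\ee_2\otimes\ee_1+o(1)$, by \eqref{geo}, \eqref{w1} and $|t-T|\le L_j^9/h_j$. Hence \eqref{w2} gives
\[
\dd_j\cdot M_j\dd_j=-\big(\tfrac12+o(1)\big)h_j .
\]
At all other labels $\varphi_j^\sharp\le e^{-c\sqrt{h_j}}$, which is negligible compared with $h_j^{-2}\int\varphi_j^\sharp$. By \eqref{w5}, integration by parts and \eqref{rj},
\[
\frac d{dt}E(U_j)=\int G_j'\cdot\dot X_j=r_j\int\varphi_j^\sharp\,\dd_j\cdot M_j\dd_j+O(r_je^{-k_j^c})=-\big(\tfrac12+o(1)\big)\dot D .
\]
The same holds for $E(U_{j+1})$ on $I_j$, since $|G_j'||\dot X_{j+1}-\dot X_j|\le k_j^7k_{j+1}^{-2/3}\dot D$.

Before $I_j$, the only force acting on $U_{j+1}$ is $G_{j+1}'$, on $I_{j+1}$. Thus, for $t\in I_j$,
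\[
E(U_{j+1}(t))=E(U_{j+1}(0))-\big(\tfrac12+o(1)\big)\big(D(t)-\epsilon_{j+2}\big).
\]
Both $\epsilon_{j+2}$ and $|E(U_{j+1}(0))-E_0|\le Ck_{j+2}^{-1/2}$ are $o(1)\epsilon_{j+1}$. Where $\vartheta_j\ne0$ we have $k_{j+1}^{-1/2}\le9D^2$, so $|E(v)-E(U_{j+1})|\le CD^2$ by \eqref{Uj}. Finally $\int A=\dot D/h_j$. With \eqref{Dp}, this proves \eqref{v1}.

\emph{Step 2: The derivatives.}
On $I_j$ we have $k_j\le D^{-1/1000}$ and $|\dot\vartheta_j|\le Ch_j$. Where $\vartheta_j\ne1$ we also have $k_{j+1}\le D^{-4}$. Since $h_i=k_i^{o(1)}$, the bounds on $v$ follow from \eqref{Uj}. By \eqref{Dp}, \eqref{rj} and \eqref{w1}, $A+|\na_{t,x}A|\le k_j^6D\le D^{0.99}$.

\emph{Step 3: The error.}
Let $W=U_{j+1}-U_j$, and let $\mathsf G_i=G_j'\circ X_i^{-1}$ for $i=j,j+1$. For some pressure $p'$,
\[
\pa_tv+\dv\big(v\otimes v+\vartheta_j(1-\vartheta_j)W\otimes W\big)+\na p'=-\dot\vartheta_jW+\mathsf G_j+(1-\vartheta_j)(\mathsf G_{j+1}-\mathsf G_j).
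\]
By \eqref{w5}, the field $\mathsf G_j$ has Lipschitz constant at most $k_j^CD$. Using \eqref{w5} again, and \eqref{w1}, we get
\[
|\mathsf G_j+\dv(A\,\dd\otimes\dd)|+|\mathsf G_{j+1}-\mathsf G_j|\le k_j^CD\big(e^{-k_j^c}+k_{j+1}^{-2/3}\big)\le k_{j+1}^{-1/2}D\le D^{1+1/2000}.
\]
The two fields on the left have zero mean, and so does $W$. Hence \eqref{v0} holds if $\cE$ is the sum of the trace-free part of $\vartheta_j(1-\vartheta_j)W\otimes W$ and
\[
\cR\big[\dot\vartheta_jW-\mathsf G_j-\dv(A\,\dd\otimes\dd)-(1-\vartheta_j)(\mathsf G_{j+1}-\mathsf G_j)\big].
\]
The terms with $W$ occur only where $\vartheta_j\ne0$, and there $|W|\le9D^2$. Since $\|W\|_{C^{1/200}}\le1$, they contribute at most $Ch_jD^2$. This proves \eqref{v3}.

The convergence of $v(t)$ follows from the summability of $\sup_t\|U_j-U_{j-1}\|_{C^{1/3}}$. The tensor in \eqref{v0} then converges in $C^{1/200}$, and so does $p$, by Schauder estimates.
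\end{proof}

\subsection{Continuation to rest}
At time $t_1$ the deficit is a positive constant, and a soft argument suffices from there on.

\begin{prop}\label{glob}
The triple $(v,p,R)$ with $R=A\,\dd\otimes\dd+\cE+\frac1{10}DI$ extends to a smooth subsolution on $(T,\infty)\times\T$ with the following properties. There is $T_1$ such that $R>0$ for $t<T_1$ and $(v,p,R)=0$ for $t\ge T_1$. Near $T_1$, $v=0$ and $R$ does not depend on $x$. The total energy $\se_*$, extended by $E_0$ to $[0,T]$, is continuous and satisfies \eqref{estar}.
\end{prop}

\begin{proof}
On $(T,t_1]$, Proposition \ref{sub} gives
\begin{equation}\label{Rlow}
R\ge\tfrac1{20}DI,\qquad\se_*=E_0-\big(\tfrac7{20}+o(1)\big)D .
\end{equation}
Near $t_1$, $v$ is a smooth unforced Euler solution. Continue it by solving
\[
\pa_tU+\dv(U\otimes U)+\na p=-\nu\chi_0(t)\Delta^2U,\qquad\dv U=0,
\]
where $\chi_0$ rises smoothly from $0$ to $1$ on $[t_1+d,t_1+2d]$. For small $d$, independent of $\nu>0$, local theory gives a smooth solution up to $t_1+2d$. It is then smooth for all later times \cite{Li}, and its energy decreases to zero.

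Let a subscript $\ell$ denote mollification in space with a nonnegative kernel, and put $R_\ell=(U\otimes U)_\ell-U_\ell\otimes U_\ell\ge0$. Let $\chi_1$ rise from $0$ to $1$ on $[t_1,t_1+d]$, and let $\chi_2$ fall from $1$ to $0$ on $[T_1-2,T_1-1]$. For $t\ge t_1$ define
\[
v=\chi_2\big((1-\chi_1)U+\chi_1U_\ell\big).
\]
Applying $\cR$ to the residual, we see that $v$ solves \eqref{ER} with stress $\chi_1\chi_2R_\ell+\cE$, where $\cE$ is trace-free and vanishes for $t\ge T_1-1$. The error $\cE$ is $O(\ell)$ on $[t_1,t_1+d]$. Afterwards it is $O(\nu\ell^{-C})$, plus $O(\ell^{-C}\|U(t)\|_{L^2})$ on $[T_1-2,T_1-1]$. Choosing $\ell$, then $\nu$, then $T_1$, we obtain $|\cE|\le\epsilon_1^2$. By convexity,
\[
E(v)+\tfrac12\chi_1\chi_2\int\tr R_\ell\le E(U)\le E_0-\big(\tfrac12+o(1)\big)\epsilon_1 .
\]
Extend $D$ by $\epsilon_1$ up to time $T_1-1$. Then let it decrease smoothly, so that it is positive before $T_1$ and zero from $T_1$ on. The stress $R=\chi_1\chi_2R_\ell+\cE+\frac1{10}DI$ has the stated properties.
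\end{proof}

Given an energy profile $\se$ with $\se_*\le\se\le E_0$, we put
\[
R_\se=R+\tfrac23(\se-\se_*)I .
\]
Then $(v,p,R_\se)$ is a subsolution with total energy $\se$, and $R_\se>0$ at all times $t>T$ with $\se(t)>0$. On $(T,t_1]$ the added term is at most $DI$.

\section{From the subsolution to weak solutions}\label{sec6}

\subsection{H\"older continuous solutions}
The following statement is a special case of \cite[Definition 3.3 and Proposition 3.2]{DRS}, where an additional small negative power of $\rho$ is allowed in the last two bounds.

\begin{prop}[Daneri--Runa--Sz\'ekelyhidi]\label{drs}
For $0<\beta<1/3$ and $\gamma_0>0$ there is $\delta_0>0$ with the following property. Let $(\hat v,\hat p,\hat R)$ be a subsolution that is smooth on $(T,T']\times\T$ and continuous on $[T,T']\times\T$, with $\hat v(T)\in C^{1/3}$ and $\hat R(T)=0$. Suppose that $\hat R=\rho(t)I+\mathring R$ with $\mathring R$ trace-free, and that for some $\alpha\in(0,1)$, some $C$, and all $t>T$,
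\[
0<\rho\le\delta_0,\qquad|\mathring R|\le\rho^{1+\gamma_0},\qquad\|\hat v(t)\|_{C^{1,\alpha}}\le C\rho^{-1},\qquad|\dot\rho|\le C .
\]
Then there are weak solutions of the Euler equations on $[T,T']$, bounded in $C^\beta(\T)$ and arbitrarily close to $\hat v$ in $H^{-1}$, whose initial value is $\hat v(T)$ and whose energy equals $E(\hat v)+\frac32\rho$ at every time.
\end{prop}

To bring our subsolution into this form we use the next lemma, which is proved in Appendix \ref{appA}.

\begin{lem}\label{shear}
Let $v$ be smooth and divergence-free on a compact time interval, let $A\ge0$ be smooth, and let $\dd$ be a constant unit vector. Let $0\le s\le1$. Let $\mu(t)$ be smooth and larger than an absolute constant, with
\[
|\dot\mu|\le\mu^{3/2},\qquad|v|\le C_0,\qquad|\na_{t,x}v|\le\mu^{0.02},\qquad A+|\na_{t,x}A|\le C_0\mu^{-2s}.
\]
Then there are a smooth divergence-free $w$ and a smooth symmetric trace-free $\cE'$ such that
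\begin{gather*}
\pa_tw+\dv(v\otimes w+w\otimes v+w\otimes w+\cE')=\dv(A\,\dd\otimes\dd),\\
\|w\|_{C^N}\le C\mu^{2N-s}\quad(N\le2),\qquad\|\cE'\|_{C^{1/200}}+\Big|E(v+w)-E(v)-\frac12\int A\Big|\le C\mu^{-s-0.97},
\end{gather*}
where $C$ depends only on $C_0$. Both $w$ and $\cE'$ vanish at time $t$ if $A$ vanishes at all times within $C/\mu(t)$ of $t$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $\gamma_0=1/4000$, and let $\delta_0$ be given by Proposition \ref{drs} for some exponent in $(\beta,1/3)$. Fix a large $J$ with $t_J<T'$ and $\epsilon_J<\delta_0/2$.

\emph{Step 1: Near the blowup time.}
On each $I_j$ with $j\ge J$, apply Lemma \ref{shear} with $\mu=D^{-0.6}$ and $s=0.8$. Its hypotheses follow from \eqref{Dp} and \eqref{v2}, with $C_0$ independent of $j$. Since $1/\mu\ll|I_j|$, the resulting $w$ and $\cE'$ vanish near the endpoints of $I_j$. On $(T,t_J]$ set
\[
\hat v=v+w,\qquad\hat p=p,\qquad\mathring R=\cE+\cE',\qquad\rho=\tfrac23\big(\se-E(\hat v)\big).
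\]
We have $\|w\|_{C^N}\le CD^{0.48-1.2N}$, and the two errors in Lemma \ref{shear} are $O(D^{1.06})$. By \eqref{v1}, \eqref{v3} and \eqref{Rlow},
\[
\tfrac1{20}D\le\rho\le D,\qquad|\mathring R|\le CD^{1+1/2000}\le\rho^{1+\gamma_0}.
\]
Moreover $\|\hat v\|_{C^1}\le CD^{-0.72}$ and $\|\hat v\|_{C^2}\le D^{-C}$. Interpolation gives $\|\hat v\|_{C^{1,\alpha}}\le C\rho^{-1}$ for a small $\alpha>0$. The derivative $\frac d{dt}E(\hat v)=\int\mathring R:\na\hat v$ is bounded, and hence so is $\dot\rho$. As $t\downarrow T$, both $w$ and $\hat R$ tend to zero uniformly. So the triple is continuous up to time $T$, with $\hat v(T)=u(T)$. Near $t_J$ it coincides with $(v,p,R_\se)$.

\emph{Step 2: Away from the blowup time.}
On $[t_J,T']$, choose $0<\rho_*<\delta_0/2$ with $R_\se>\rho_*I$. On a short interval to the right of $t_J$ we have $R_\se=\rho_\se(t)I$, with $\rho_*<\rho_\se\le\epsilon_J$. Let $\chi(t)$ rise from $0$ to $1$ in the interior of that interval. By Nash's decomposition of positive definite matrix fields \cite{Na}, $\chi\,(R_\se-\rho_*I)$ is a finite sum $\sum_iA_i\,\dd_i\otimes\dd_i$, with constant unit vectors $\dd_i$ and smooth $A_i\ge0$ that vanish near $t_J$.

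Apply Lemma \ref{shear} to these terms one after another, with $s=0$ and larger and larger constants $\mu$. The remaining stress is $((1-\chi)\rho_\se+\chi\rho_*)I$ plus an arbitrarily small trace-free error. The total energy changes by an arbitrarily small smooth function of $t$, which we absorb in the isotropic part. The bounds on $\|\hat v\|_{C^{1,\alpha}}$ and $\dot\rho$ hold on $[t_J,T']$ by compactness.

\emph{Step 3: Conclusion.}
Proposition \ref{drs} now gives weak solutions on $[T,T']$ with initial value $u(T)$ and energy $\se$. They accumulate at $\hat v$, and none of them equals $\hat v$, because $\rho>0$. So there are infinitely many. They are weakly continuous in time and bounded in a H\"older space with exponent above $\beta$, so they lie in $C([T,T'];C^\beta)$. Joining them to $u|_{[0,T]}$ proves (ii).

If the integral in (i) were finite, the classical solution would extend beyond $T$ \cite{BKM}. By weak-strong uniqueness \cite{BDS}, every solution in (ii) would then have energy $E_0$ on a neighborhood of $T$. Choosing $\se$ strictly decreasing after $T$ gives a contradiction. This proves (i).
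\end{proof}

\subsection{Solutions with the local energy inequality}
As in \cite{GK}, we include the energy flux among the unknowns. Let
\[
\cZ(w)=\big(w,\ w\otimes w,\ \tfrac12|w|^2w\big)\in\R^{12}.
\]
For a given smooth $p$, consider the linear system for $z'=(v',V',m')$, with $V'$ symmetric,
\begin{equation}\label{lin}
\dv v'=0,\qquad\pa_tv'+\dv V'=0,\qquad\tfrac12\pa_t\tr V'+\dv(m'+pv')=0 .
\end{equation}
The next lemma is proved in Appendix \ref{appB}.

\begin{lem}\label{tartar}
Let $v$, $p$, a matrix field $R>0$ and a vector field $\mathsf J$ be smooth on a small closed space-time cube $\mathsf Q$. Put
\[
z=\big(v,\ v\otimes v+R,\ \tfrac12(|v|^2+\tr R)v+Rv+\mathsf J\big),\qquad N=C\sup_{\mathsf Q}\Big(1+|v|+|R|+\frac{|\mathsf J|}{\lambda_{\min}(R)}\Big),
\]
with a large absolute $C$. There are infinitely many measurable $u$ on $\mathsf Q$, with $|u|\le N$, such that $(\cZ(u)-z)\mathbf 1_{\mathsf Q}$ solves \eqref{lin} in the sense of distributions on $\R\times\T$.
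\end{lem}

\begin{proof}[Proof of Theorem \ref{thm2}]
On the open set $\mathcal O=\{t>T,\ \se(t)>0\}\times\T$, define
\[
\mathsf J=-\tfrac12(\tr R_\se)v-\na\Delta^{-1}\big(\tfrac12\pa_t\tr R_\se+R_\se:\na v\big).
\]
The expression in the last parentheses has mean $\dot\se$. Multiplying \eqref{ER} by $v$, we obtain
\begin{equation}\label{bal}
\tfrac12\pa_t(|v|^2+\tr R_\se)+\dv\Big(\tfrac12(|v|^2+\tr R_\se)v+R_\se v+\mathsf J+pv\Big)=\dot\se .
\end{equation}
Tile $\mathcal O$ by a locally finite family of small cubes. For $t\le t_1$, choose them so small that on each cube $D$ varies by at most a factor $2$, and $v$ oscillates by at most $D^2$. Apply Lemma \ref{tartar} to $(v,p,R_\se,\mathsf J)$ on each cube. Adding \eqref{lin} to \eqref{ER} and \eqref{bal} shows that the resulting $u$ solves the Euler equations and \eqref{lei} in $\mathcal O$. Integrating the last equation of \eqref{lin} in $x$, for each cube, gives $E(u(t))=\se(t)$ for a.e.\ $t$.

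For $t\le t_1$, \eqref{v2}, \eqref{v3} and \eqref{Rlow} give $|\mathsf J|\le CD^{0.98}$, and therefore $|u|\le CD^{-0.02}$. The field $(u-v)\mathbf 1_{\mathsf Q}$ is divergence-free and supported in a small cube, so it has zero spatial mean. Hence
\[
\int|u-v|^2=\int\tr R_\se-2\int v\cdot(u-v)\le CD,\qquad\int|u-v|^3\le CD^{0.98}.
\]
Thus $u(t)\to u(T)$ in $L^3$ as $t\downarrow T$, outside a null set of times. The pressure is bounded on both sides of $T$. It follows that the equations and \eqref{lei} hold across $t=T$ when $u$ is joined to the classical solution.

For $t\ge t_1$ the field $u$ is bounded, since $\mathsf J=0$ near and after $T_1$. If $\se$ vanishes from some time on, we extend $u$ by zero. The equations hold across that time because $E(u(t))\to0$. The infinitely many choices in a single cube give infinitely many solutions.
\end{proof}

\section{Concluding remarks}\label{sec7}

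We have shown that a singularity formed from smooth data can be followed by a loss of kinetic energy, with any H\"older exponent below $1/3$. Neither the global nor the local energy inequality determines the flow after that time.

Several questions remain. Firstly, the two theorems produce different solutions, and we do not obtain H\"older continuity and the local energy inequality together. Secondly, the solutions after time $T$ come from convex integration. We do not show that they are limits of Navier--Stokes flows. Thirdly, our data are dense in $C^\theta$, but they are finely tuned and we make no claim of stability. The singularities of \cite{CH1,CH2} are stable within a symmetry class. It would be interesting to know whether their swirl can drive a similar inverse cascade, since this would give dissipation for an open set of data in that class.

\appendix
\section{Two convex integration lemmas}

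\subsection{Proof of Lemma \ref{shear}}\label{appA}
As in \cite{DLS13}, we let the phases move with locally constant velocities. Choose smooth $\zeta$ supported in $(-1,1)$ and $\chi$ supported in $(-1,1)^4$, such that in each case the squares of the integer translates sum to one. For $\iota=(l,\kappa)\in\Z\times\Z^4$, with the spatial part of $\kappa$ taken modulo $2^l$, put
\[
\chi_\iota(t,x)=\zeta(\log_2\mu(t)-l)\,\chi\Big(\frac{2^l}{2\pi}(t,x)-\kappa\Big).
\]
Then $\sum\chi_\iota^2=1$. The supports have bounded overlap and diameter $O(1/\mu)$, and $\mu$ is comparable to $2^l$ near each of them. The first time derivative and each space derivative of $\chi_\iota$ cost $C\mu$.

Let $c(\iota)\in\{0,\dots,31\}$ encode the parities of $l$ and $\kappa$, and set $\lambda_\iota=4^l16^{c(\iota)}$. Then $\lambda_\iota$ is comparable to $\mu^2$. Distinct indices with overlapping supports have frequencies that differ by a factor of at least $4$. Let $v_\iota,A_\iota$ be the values of $v,A$ at some point of the support of $\chi_\iota$. Fix a unit vector $\xi\perp\dd$. In local coordinates, define
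\[
\psi_\iota=\sqrt{2A_\iota}\,\chi_\iota,\qquad\Theta_\iota=\lambda_\iota\xi\cdot(x-v_\iota t),\qquad w_\iota=\lambda_\iota^{-1}(\dd\,\pa_\xi-\xi\,\pa_\dd)(\psi_\iota\sin\Theta_\iota),
\]
and $w=\sum w_\iota$. Each $w_\iota$ is divergence-free with zero mean, and $w_\iota=\psi_\iota\cos\Theta_\iota\,\dd+O(\mu^{-s-1})$. The bounds on $w$ follow.

The linear terms $\pa_tw_\iota+\dv(v\otimes w_\iota+w_\iota\otimes v)$ are the divergence of
\[
\lambda_\iota^{-1}(\pa_t\psi_\iota+v_\iota\cdot\na\psi_\iota)\sin\Theta_\iota\,(\dd\otimes\xi-\xi\otimes\dd)+(v-v_\iota)\otimes w_\iota+w_\iota\otimes(v-v_\iota)=O(\mu^{-s-0.98}).
\]
Next, $\sum A_\iota\chi_\iota^2=A+O(\mu^{-2s-1})$. So, up to $O(\mu^{-2s-1})$, the tensor $w\otimes w-A\,\dd\otimes\dd$ is a sum of terms $\psi\cos\Theta\,\dd\otimes\dd$. Here $\psi=\frac12\psi_\iota\psi_{\iota'}$, $\Theta=\Theta_\iota\pm\Theta_{\iota'}$, and $\na\Theta=\lambda\xi$ with $|\lambda|\ge c\mu^2$. For each such term,
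\[
\dv(\psi\cos\Theta\,\dd\otimes\dd)=\dv\Big[\lambda^{-1}\sin\Theta\,\big(\pa_\dd\psi\;\dd\otimes\xi-\pa_\xi\psi\;\dd\otimes\dd\big)\Big],
\]
and the bracket is $O(\mu^{-2s-1})$.

The total error is therefore $\dv\mathsf N$, where $|\mathsf N|+\mu^{-2}|\na\mathsf N|\le C\mu^{-s-0.98}$. We set $\cE'=-\cR\dv\mathsf N$ and interpolate to obtain the $C^{1/200}$ bound. The energy estimate follows from
\[
\int v\cdot w_\iota=\int(v-v_\iota)\cdot w_\iota,\qquad\int\psi\cos\Theta=-\lambda^{-1}\int\pa_\xi\psi\,\sin\Theta .
\]
The statement on supports holds because $w_\iota=0$ whenever $A_\iota=0$.\qed

\subsection{Proof of Lemma \ref{tartar}}\label{appB}
We follow the Baire category method of \cite{DLS09}. Let $\mathcal K=\{\cZ(w):|w|\le N\}$, and let $\mathcal U$ be the interior of its convex hull.

\emph{Step 1: The values of $z$ lie in $\mathcal U$.}
We have $z=\mathbb E\,\cZ(v+\mathsf x)$ for any random vector $\mathsf x$ with mean zero, covariance $R$ and $\frac12\mathbb E|\mathsf x|^2\mathsf x=\mathsf J$. Write $\lambda=\lambda_{\min}(R)$ and $\mathsf J=|\mathsf J|\omega$ with $|\omega|=1$. With probability $\frac12$, let $\mathsf x$ follow the centered law on the two points $x_\pm\omega$, where $x_+x_-=-\lambda$ and $x_++x_-=4|\mathsf J|/\lambda$. This law has variance $\lambda$ and third moment $4|\mathsf J|$. With probability $\frac12$, let $\mathsf x$ follow a symmetric six-point law with covariance $2R-\lambda\,\omega\otimes\omega>0$. Then $\mathsf x$ has the required moments, and $|v+\mathsf x|\le N/2$. The same construction works for nearby $(v,R,\mathsf J)$. Since $(v,R,\mathsf J)\mapsto z$ is a diffeomorphism of $\R^{12}$, we get $z\in\mathcal U$.

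\emph{Step 2: Segments.}
Let $z_0\in\mathcal U$. By Carath\'eodory's theorem, $z_0$ is a convex combination $\sum_{i=1}^{13}\theta_i\cZ(w_i)$ with $|w_i|\le N$, and we may assume that $\theta_1$ is the largest weight. Let $\bar z$ be the longest of the vectors $\frac12\theta_i(\cZ(w_i)-\cZ(w_1))$. The points $z_0\pm2\bar z$ lie in the convex hull of $\mathcal K$. Hence $[z_0-\bar z,z_0+\bar z]\subset\mathcal U$, and $|\bar z|\ge\operatorname{dist}(z_0,\mathcal K)/24$.

\emph{Step 3: Localized waves.}
Given $w_+\ne w_-$, put $\bar v=w_+-w_-$, $\bar c=\frac12(w_++w_-)$ and $\bar s=\frac14(|w_+|^2+|w_-|^2)-|\bar c|^2$. Then
\[
\cZ(w_+)-\cZ(w_-)=(\bar v,\ \bar V,\ \bar V\bar c+\bar s\bar v),\qquad\bar V=\bar c\otimes\bar v+\bar v\otimes\bar c .
\]
Let $\xi\perp\bar v$ be a unit vector and $\Theta=\lambda\xi\cdot(x-\bar ct)$, with $\lambda$ large. Let $\chi$ be a cutoff supported in a small ball, and let $p_0$ be the value of $p$ at its center. Define $y=\lambda^{-3}(\bar v\,\pa_\xi-\xi\,\pa_{\bar v})(\chi\sin\Theta)$ and
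\[
v'=-\Delta y,\qquad V'=\bar c\otimes v'+v'\otimes\bar c+(\pa_t+\bar c\cdot\na)(\na y+\na y^T),\qquad m'=V'\bar c+(\bar s+p_0-p)v' .
\]
Since $\dv y=0$ and $\frac12\tr V'=\bar c\cdot v'$, this triple solves \eqref{lin}. It equals
\[
\chi\cos\Theta\,\big(\cZ(w_+)-\cZ(w_-)\big)+O(1/\lambda)+O(|p-p_0|),
\]
and it tends weakly to zero as $\lambda\to\infty$.

\emph{Step 4: Baire category.}
Let $\mathcal X_0$ be the set of smooth solutions $z'$ of \eqref{lin} that are compactly supported in the interior of $\mathsf Q$ and satisfy $z+z'\in\mathcal U$ on $\mathsf Q$. By Step 1, $0\in\mathcal X_0$. The weak $L^2$ closure $\mathcal X$ of $\mathcal X_0$ is a compact metrizable space.

Let $z'\in\mathcal X_0$. Cover most of $\mathsf Q$ by finitely many small disjoint balls, and apply Steps 2 and 3 in each ball. This gives $z_i'\in\mathcal X_0$ converging weakly to $z'$, with
\begin{equation}\label{pert}
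\liminf_i\|z_i'-z'\|_{L^2}^2\ge c\int_{\mathsf Q}\operatorname{dist}(z+z',\mathcal K)^2 .
\end{equation}
The identity map from $\mathcal X$ to $L^2$ with the strong topology is of Baire class one, so its continuity points are dense in $\mathcal X$. By \eqref{pert} and a diagonal argument, every continuity point $z'$ satisfies $z+z'\in\mathcal K$ a.e. That is, $z+z'=\cZ(u)$ with $|u|\le N$. Since $R>0$, the point $0$ is not of this kind. So infinitely many such points accumulate at $0$.\qed

\end{document}
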